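\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\Sh}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Minimal Submanifolds with Arbitrary Topology]{Minimal Submanifolds with Arbitrary Topology in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every connected noncompact manifold is diffeomorphic to a properly embedded minimal submanifold of a Euclidean space whose dimension depends only on that of the manifold.
\end{abstract}

\maketitle

\section{Introduction}

Proper minimal surfaces are now known to exist with every noncompact topological type. Ferrer, Mart\'in and Meeks \cite{FMM} immersed every open surface properly and minimally in $\R^3$. For orientable surfaces, Alarc\'on and L\'opez \cite{AL} also prescribed the conformal structure, and with Forstneri\v c \cite{AFL} they obtained proper embeddings in $\R^5$. Mart\'in and White \cite{MW} and Coskunuzer \cite{Co} realized every open orientable surface as a properly embedded area minimizing surface, in $\mathbb H^3$ and in $\mathbb H^2\times\R$ respectively.

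Our subject is the corresponding question in higher dimensions: {\em Which $n$-manifolds occur as complete minimal submanifolds of Euclidean space?}

Closed manifolds do not, since the coordinate functions are harmonic. For $n\geq3$, the known proper examples have special topology. They include products, symmetric and calibrated examples, and complex submanifolds. The last class consists of the Stein manifolds, which have homotopy dimension at most $n/2$; see \cite{Fo}. Other examples are obtained by joining planes with necks \cite{FP,AP}, and Aryan and McWeeney \cite{AM} recently used gluing to construct complete nonproper hypersurfaces of infinite topology. For a general open Riemannian manifold, Greene and Wu \cite{GW} found a proper embedding by harmonic functions, but it is not isometric and its image need not be minimal. As far as we know, the question has been open in every dimension $n\geq 3$. We prove that compactness is the only obstruction.

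\begin{thm}\label{main1}
For every $n\geq2$ there is an integer $N(n)$ such that every open $n$-manifold admits a proper minimal embedding in $\R^{N(n)}$.
\end{thm}

The manifold may be nonorientable and may have infinite topology. For instance, the theorem applies to the Whitehead manifold, to every exotic $\R^4$, and to $S\times\R$ for every closed connected manifold $S$. It follows from an approximation theorem of Runge type, which also holds in a ball.

\begin{thm}\label{main2}
Let $N\geq N(n)$, and let $\mathbb B$ be $\R^N$ or an open ball in $\R^N$. Let $K$ be a compact smooth domain in an open $n$-manifold $M$, such that no component of $M-K$ is relatively compact. Then every minimal immersion of a neighborhood of $K$ into $\mathbb B$ can be approximated in $C^\infty(K)$ by complete, proper, minimal embeddings $M\to\mathbb B$.
\end{thm}

The strategy comes from \cite{Co} and its predecessors \cite{FMM,MW}. One builds the submanifold one handle at a time along an exhaustion. Each handle is a thin bridge placed so far away that the part already built hardly moves. In \cite{Co,MW} the bridges lie in the asymptotic boundary, and the asymptotic Plateau problem supplies the new surface. We have no such tool in $\R^N$. Instead we show that the whole boundary of a compact minimal submanifold can be moved arbitrarily far away, with no change of topology and an arbitrarily small change of the original piece (Theorem \ref{push}). This is the main step. Bridges of any index less than $n$ are then attached to the distant boundary (Theorem \ref{bridge}).

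Several other ingredients have earlier sources. The bridge principle along arcs is due to Smale \cite{Sm} and White \cite{Wh}. For surfaces, the boundary can be moved by the Riemann--Hilbert method \cite{AF}. That method depends on complex analysis, and Theorem \ref{push} is a substitute for it. Moving orthogonally to the position vector, so as to gain length inside a ball, is Nadirashvili's idea \cite{Nad}. We also use Nash's decomposition of a metric into squares and his spirals \cite{Nash}, a model of cohomogeneity one in the sense of \cite{HL}, and the commutator method for Carleman estimates \cite{Ho}.

Section \ref{secprem} collects the basic tools. Section \ref{secbridge} contains the two operations on the boundary, and Section \ref{secmain} combines them to prove the theorems above. Section \ref{secremarks} lists what remains open. An asymptotic expansion and a Carleman estimate are proved in the appendix.

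\section{Preliminaries}\label{secprem}

\noindent{\bf Conventions.} Manifolds and maps are smooth, $n\geq2$ and $m=n-1$. An {\em open} manifold is connected, noncompact and without boundary. A {\em domain} is a compact $n$-dimensional submanifold with boundary of an open $n$-manifold $M$. A minimal immersion of a compact set is understood to be defined on a neighborhood of that set. Approximation is in the $C^\infty$ topology. A {\em shell} is a nonempty set
$$\Sh(r,r')=\{y\in\R^N : r<|y|<r'\}.$$
We allow $r<0$, in which case it is a ball.

\medskip

Let $G$ be an immersion in $\R^N$, not necessarily minimal, with second fundamental form $A$ and mean curvature vector $H$. Its Jacobi operator on normal fields is
$$Ju=\Delta^\perp u+\mathcal Bu,\qquad \mathcal Bu=\sum_{i,j}\la u,A_{ij}\ra A_{ij}.$$
It is formally self-adjoint. For a small normal field $u$, project the mean curvature vector of $G+u$ to the normal bundle of $G$. The result is
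$$H+Ju+Q(u),$$
where $Q$ is a smooth function of $(u,\nabla u,\nabla^2u)$ vanishing to second order at $0$. This expression is zero exactly when $G+u$ is minimal. We write $\|\cdot\|$ for the $L^2$ norm.

\begin{lem}\label{linear}
Let $G$ be an immersion of an open subset $O$ of $M$.
\begin{enumerate}
\item For each compact $Z\subset O$ there is a constant $C$ such that $\|u\|\leq C\|Ju\|$ for all $u$ supported in $Z$.
\item If $Z\subset O$ is a union of two disjoint smooth closed balls, then every solution of $Ju=0$ near $Z$ is a uniform limit on $Z$ of solutions on $O$.
\end{enumerate}
\end{lem}

\begin{proof}
By Aronszajn's unique continuation theorem \cite{Ar}, a solution of $Ju=0$ on a connected open set is zero if it vanishes near one point. If (1) failed, elliptic estimates and Rellich's theorem would give a nonzero solution with compact support. This is impossible, as $O$ has no compact component.

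Part (2) is a case of the Lax--Malgrange theorem \cite{La,Ma}. That theorem gives the approximation for any elliptic operator whose adjoint has unique continuation, provided no component of $O-Z$ is relatively compact in $O$.
\end{proof}

The next lemma turns approximate solutions into exact ones. Since we impose no boundary condition, it needs an estimate only for compactly supported fields.

\begin{lem}[Correction]\label{correct}
Let $b\geq1$. For small $\e>0$, let $G_\e$ be an immersion of an $n$-manifold in $\R^N$, and let $K_\e$ be a compact subset of that manifold. Suppose that the intrinsic $4$-neighborhood $\Omega_\e$ of $K_\e$ is relatively compact, and that, with constants $C_i$ independent of $\e$,
\begin{enumerate}
\item[(a)] $\Omega_\e$ has volume at most $\e^{-b}$, and $|\nabla^iA|\leq C_i$ on $\Omega_\e$ for all $i\geq 0$;
\item[(b)] $\|u\|\leq\e^{-b}\|Ju\|$ for all $u$ with compact support in $\Omega_\e$;
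\item[(c)] $|\nabla^iH|\leq C_i\e^{3b}$ on $\Omega_\e$ for all $i\geq0$.
\end{enumerate}
Then for small $\e$ there is a normal field $u_\e$, with $\|u_\e\|_{C^3}\leq\e^b$, such that $G_\e+u_\e$ is a minimal immersion of $K_\e$.
\end{lem}

\begin{proof}
By (a), the immersion is a graph with uniformly bounded derivatives on balls of a fixed radius. So the local Sobolev and elliptic estimates are uniform. Fix an integer $\sigma>n/2+1$. Choose cutoffs with uniformly bounded derivatives: $\theta$ equals $1$ on the $1$-neighborhood of $K_\e$ and is supported in the $2$-neighborhood, while $\tilde\theta$ equals $1$ on the $2$-neighborhood and is supported in the $3$-neighborhood.

For $w\in L^2(\Omega_\e)$, the functional $Ju\mapsto\int\la u,w\ra$ has norm at most $\e^{-b}\|w\|$ by (b). The Riesz theorem gives a weak solution $v$ of $Jv=w$, linear in $w$, with $\|v\|\leq\e^{-b}\|w\|$. Put $\mathcal Rw=\tilde\theta v$. For $w$ supported in $\supp\theta$, interior estimates give
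$$\|\mathcal Rw\|_{H^{\sigma+2}}\leq C\e^{-b}\|w\|_{H^\sigma}.$$
We also have $\|\theta H\|_{H^\sigma}\leq C\e^{5b/2}$ and, for $u,v$ small in $H^{\sigma+2}$,
$$\|\theta(Q(u)-Q(v))\|_{H^\sigma}\leq C\big(\|u\|_{H^{\sigma+2}}+\|v\|_{H^{\sigma+2}}\big)\|u-v\|_{H^{\sigma+2}}.$$
Hence $w\mapsto-\theta(H+Q(\mathcal Rw))$ preserves a ball of radius $O(\e^{5b/2})$ and has Lipschitz constant $O(\e^{b/2})$ there. For its fixed point $w$, the field $u_\e=\mathcal Rw$ solves $H+Ju_\e+Q(u_\e)=0$ near $K_\e$, and its $C^3$ norm is $O(\e^{3b/2})$. It is smooth near $K_\e$ by elliptic regularity.
\end{proof}

If a minimal normal graph over a fixed minimal immersion is $C^3$ small, then Schauder estimates make it $C^\infty$ small on compact subsets. We use this without further mention.

\begin{lem}[General position]\label{generic}
If $N\geq2n+1$, every minimal immersion $F$ of a domain $K$ in $\R^N$ can be approximated by minimal embeddings of $K$.
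\end{lem}

\begin{proof}
There is an open neighborhood of the diagonal of $K\times K$ in which all maps $C^1$ close to $F$ separate distinct points. Let $Z$ be its complement, and let $(x,x')\in Z$. The normal part of a constant vector solves $Ju=0$. Apply Lemma \ref{linear}(2) to such fields near $x$ and to $0$ near $x'$. We get solutions $u$ for which the vectors $u(x)-u(x')$, together with the image of $dF_x$, span $\R^N$. Finitely many solutions $u_1,\dots,u_d$ do this for all of $Z$.

Construct $\theta,\tilde\theta,\mathcal R$ as above on a small neighborhood of $K$, using Lemma \ref{linear}(1). The implicit function theorem, applied to $w=-\theta Q(\tilde\theta\sum\tau_iu_i+\mathcal Rw)$, gives a $C^1$ family of minimal immersions
$$F_\tau=F+\sum\tau_iu_i+O(|\tau|^2)$$
of $K$. The map $(x,x',\tau)\mapsto F_\tau(x)-F_\tau(x')$ is a submersion near $Z\times\{0\}$. Its zero set there has dimension $2n+d-N<d$. So $F_\tau$ is injective for almost every small $\tau\in\R^d$.
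\end{proof}

\begin{lem}[Exhaustion]\label{exhaust}
Let $K\subset M$ be as in Theorem \ref{main2}. There is an exhaustion $K=K_0\subset K_1\subset\cdots$ of $M$ by domains such that $K_{i+1}$ is obtained from $K_i$ by adding a collar and at most one handle, of index at most $n-1$.
\end{lem}

\begin{proof}
Take any exhaustion by domains starting with $K$. Add to each term the relatively compact components of its complement, and pass to a subsequence. Every component of the cobordism between consecutive terms now meets the outer boundary. Such a cobordism has a handle decomposition without $n$-handles \cite[Theorem 8.1]{Mi}. Add the handles one at a time.
\end{proof}

Finally, we need Nash's decomposition with phases whose gradients have constant length.

\begin{lem}\label{nash}
There is an integer $q=q(n)$ with the following property. Let $(\Sigma,\gamma_0)$ be a closed Riemannian $m$-manifold, and let $\gamma=\e^{-2}\gamma_0$ with $\e$ small. Then there are finitely many $\gamma$-balls $B_\alpha=B(x_\alpha,3)$, $\alpha\in\mathcal A$, and real functions $\phi_\alpha\in C^\infty(B_\alpha)$ and $\chi_\alpha\in C_c^\infty(B_\alpha)$, such that
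$$|d\phi_\alpha|_\gamma^2=m,\qquad \sum_\alpha\chi_\alpha^2\,d\phi_\alpha^2=\gamma .$$
Each $B_\alpha$ meets $B_\beta$ for at most $q$ indices $\beta$. All derivatives of $\chi_\alpha$ and $d\phi_\alpha$ are bounded independently of $\e$ and $\alpha$.
\end{lem}

\begin{proof}
Let $d=m(m+1)/2$. There are unit vectors $v_1,\dots,v_d\in\R^m$ such that the $v_i\otimes v_i$ form a basis of the symmetric tensors in which the identity has positive coefficients. Indeed, take any basis of squares, change coordinates so that its sum is the identity, and normalize.

Choose a maximal $1$-separated subset of $(\Sigma,\gamma)$. For its points $z$, choose $\theta_z$ supported in $B(z,2)$, with bounded derivatives and $\sum\theta_z^2=1$. Identify $T_z\Sigma$ isometrically with $\R^m$. Let $\phi_{z,i}$ be $\sqrt m$ times the signed distance from the local hypersurface $\exp_z(v_i^\perp)$.

As $\e\to0$, the metric $\gamma$ converges smoothly to the flat one on balls of fixed radius. Hence $\gamma=\sum_ic_{z,i}\,d\phi_{z,i}^2$ on $B(z,3)$, with $c_{z,i}$ smoothly close to positive constants. Put $\alpha=(z,i)$, $x_\alpha=z$ and $\chi_\alpha=\theta_z\sqrt{c_{z,i}}$. Comparing volumes, we can take $q=14^md$.
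\end{proof}

\section{Bridges near Infinity}\label{secbridge}

\subsection{Bridges of any index}

\begin{thm}\label{bridge}
Let $N\geq2n+1$. Let the domain $K'$ be obtained from the domain $K$ by adding a collar and a handle of index $k\leq n-1$. Let $F$ be a minimal immersion of $K$ in $\R^N$ which maps $\partial K$ into a shell $\Sh$. Then $F$ can be approximated on $K$ by minimal immersions of $K'$ which map $K'-\Int K$ into $\Sh$.
\end{thm}

\begin{proof}
Let $D$ be the core disk of the handle, extended through the collar so that $D\cap K=\partial D$. The domain $K'$ embeds in any neighborhood of $K\cup D$ by a map which is the identity on $K$. So it suffices to approximate $F$ by minimal immersions of $K\cup D$ which map $\partial K\cup D$ into $\Sh$.

The shell is $(N-2)$-connected. By this and Whitney's immersion theorem, there is an immersion $G$ of a neighborhood of $K\cup D$, with $G(D)\subset\Sh$, which equals $F$ near $K$. Choose coordinates $(y',y_n)$ near $D$ with $D\subset\{y_n=0\}$. This is where $k<n$ is used.

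Let $j\geq2$, and let $\nu(y')$ be normal along $\{y_n=0\}$. Adding $y_n^j\nu(y')$ to $G$ changes $H$ by
$$j(j-1)g^{nn}y_n^{j-2}\nu+O(y_n^{j-1}).$$
We can therefore remove the Taylor coefficients of $H$ in $y_n$ one at a time. All the corrections vanish at those $y'$ for which $G$ is already minimal near $(y',0)$. Sum them by Borel's lemma, and shrink the neighborhood of $D$. The new immersion $G$ equals $F$ near a compact neighborhood $K_1$ of $K$, and its mean curvature vanishes to infinite order along $D$.

Apply Lemma \ref{correct} to $G_\e=\e^{-1}G$ and $K_\e=K_1\cup D$, with $b=n+2$. Here $\Omega_\e$ is the $4\e$-neighborhood of $K_1\cup D$ in the metric of $G$, so (a) and (c) hold. Lemma \ref{linear}(1) gives (b), with constant $C\e^{-2}$. The minimal immersions $G+\e u_\e$ converge to $G$ in $C^3$ on $K_1\cup D$, and the theorem follows.
\end{proof}

\subsection{Moving the boundary toward infinity}

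\begin{thm}\label{push}
There is an integer $N(n)\geq2n+1$ such that the following holds for $N\geq N(n)$. Let $r_0<r_1<r_2<r_3$. Let $F$ be a minimal immersion of a domain $K$ in $\R^N$ with $F(\partial K)\subset\Sh(r_0,r_1)$, and let $K^+$ be $K$ with a collar added. Then $F$ can be approximated on $K$ by minimal immersions $F^+$ of $K^+$ such that
\begin{enumerate}
\item $F^+(K^+-\Int K)\subset\Sh(r_0,r_3)$;
\item $F^+(\partial K^+)\subset\Sh(r_2,r_3)$;
\item in the metric induced by $F^+$, the distance from $K$ to $\partial K^+$ is greater than $\sqrt{r_2^2-r_1^2}$.
\end{enumerate}
\end{thm}

\noindent{\em The model.} Let $\mathcal P$ be the set of tuples $(\chi_j,\xi_j)_{j=1}^q$ in $\R\times\R^m$ with
$$|\xi_j|^2=m,\qquad\sum\chi_j^2\,\xi_j\otimes\xi_j=I.$$
Taking the trace gives $\sum\chi_j^2=1$, so $\mathcal P$ is compact. The map $\mathbf e(\psi)=(\chi_je^{i\xi_j\cdot\psi})_j$ is an isometric immersion of $\R^m$ in the unit sphere of $\C^q$, and $\Delta\mathbf e=-m\mathbf e$. Define functions of $s\in\R$ by
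$$f=\sqrt{1+\rho^2},\qquad\rho'=\sqrt{1-f^{-2m}},\qquad T'=f^{-m},$$
with $\rho(0)=1$ and $T(s)-s\to0$ as $s\to-\infty$. Then $\rho\asymp e^{\sqrt m\,s}$ as $s\to-\infty$, and $\rho=s+O(1)$ as $s\to+\infty$. Put
$$Y(\psi,s)=\big(\psi,\;T(s),\;\rho(s)\,\mathbf e(\psi)\big)\in\R^n\times\C^q .$$
The induced metric is $ds^2+f^2|d\psi|^2$. We have $(f^mT')'=0$. Also $\rho''=m\rho f^{-2m-2}$, so that
$$\rho''+m\frac{f'}f\rho'-\frac m{f^2}\rho=0 .$$
Thus the coordinates of $Y$ are harmonic, and $Y$ is minimal. It is asymptotic to an $n$-plane as $s\to-\infty$. As $s\to+\infty$, it opens into the cone over $\mathbf e$, in directions orthogonal to that plane. For $m=q=1$ it is the graph of a complex exponential. In the variable $\zeta=\int_0^s ds/f$, its metric is $f^2(d\zeta^2+|d\psi|^2)$.

\medskip

\noindent{\em Notation and setup.} Add to $K$ a thin collar which $F$ maps into $\Sh(r_0,r_1)$. Call the result $K'$, and put $\Sigma=\partial K'$. Let $\Phi=\e^{-1}F$, let $\gamma$ be the metric that $\Phi$ induces on $\Sigma$, and apply Lemma \ref{nash} to $\gamma$. Let $(x,t)$ be Fermi coordinates along $\Sigma$ for the metric of $\Phi$, with $t<0$ inside $K'$. On $\Sigma$ we always use $\gamma$-normal coordinates. For $|t|\leq1$, all derivatives of $\Phi$ of positive order are bounded independently of $\e$.

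Put $s=t/\e$ and $\ell=(\log\e)^2$, and regard $\rho,f,T,\zeta$ as functions on $\Sigma\times\R$. We write $y=O_*(\vartheta)$ if $y$ and each of its iterated derivatives by $\e\partial_x$ and $\partial_\zeta$ are bounded by a constant times $\vartheta$. The constants do not depend on $\e$ or on the point.

\begin{defn}\label{close}
A family of immersions $G_\e$ of $\Sigma\times\{-3\e^{-1/20}\leq s\leq\e^{-3}\}$ in $\R^N$ is {\em close to the model} if the following holds at each point $(x_0,s_0)$. Center the coordinates $x$ at $x_0$, and put $\psi=x/\e$. Then, for some element of $\mathcal P$ and some affine isometric embedding $\iota$ of $\R^n\times\C^q$ in $\R^N$,
$$G_\e-\iota\circ Y=O_*(\e^{3/4}f)\qquad\text{for } |\psi|\leq1,\ |\zeta-\zeta(s_0)|\leq1 .$$
\end{defn}

\noindent{\em Outline of the proof.} Step 1 attaches a slowly varying copy of $Y$ along $\Sigma$, using extra coordinates, and makes it minimal up to an error of order $\e^L$. Step 2 places the extra coordinates inside $\R^N$, in directions along which $F$ vanishes to high order. Step 3 shows that inverting the Jacobi operator costs a factor $\e^{-b}$, where $b$ does not depend on $L$, $N$ or $F$. Step 4 applies Lemma \ref{correct}.

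\begin{proof}[Proof of Theorem \ref{push}]
Let $\Lambda=\Lambda(n)\geq200$ be the constant of Lemma \ref{carleman}, and set
$$b=8\Lambda+4n,\qquad L=3b,\qquad N(n)=\binom{n+L+1}{n}+2q .$$
Constants $C$ may depend on everything except $\e$.

\medskip

\noindent{\bf Step 1:} {\em An approximate solution in a larger space.}

\smallskip

Lemma \ref{expansion} provides an immersion
$$\Psi=(X,W):\Sigma\times\{-2\ell\leq s\leq\e^{-3}\}\to\R^N\times\C^{\mathcal A},$$
$$X=\Phi(x,0)+\e U,\qquad W_\alpha=\e a_\alpha e^{i\phi_\alpha/\e},$$
with the following properties.
\begin{enumerate}
\item[(i)] $U=T\,\partial_t\Phi(x,0)+O_*(\e^{3/4})$ and $a_\alpha=\rho\chi_\alpha+O_*(\e^{3/4}f)$. Moreover $a_\alpha=0$ for $x\notin\supp\chi_\alpha$.
\item[(ii)] The mean curvature vector of $\Psi$ is $O_*(\e^{L-1}/f)$.
\item[(iii)] $\Psi-(\Phi(x,\e s),0)=O_*(\e^{L+1})$ for $s\leq-\ell$.
\item[(iv)] Let $v\in\R^N$ be a unit vector such that $\la\Phi,v\ra$ and all its derivatives are $O(\e^{L+1})$ on $B_\alpha\times[-1,1]$. Then $\la X,v\ra=O_*(\e^{L+1})$ for $x\in B_\alpha$.
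\end{enumerate}

\medskip

\noindent{\bf Step 2:} {\em An approximate solution in $\R^N$.}

\smallskip

Choose $2$-planes $E_\alpha\subset\R^N$ one after another. We require $E_\alpha$ to be orthogonal to all partial derivatives of $F$ at $x_\alpha$ of orders $0,\dots,L+1$. We also require it to be orthogonal to each earlier $E_\beta$ for which $B_\beta$ meets $B_\alpha$. This is possible since $N\geq N(n)$. Fix linear isometries $\iota_\alpha:\C\to E_\alpha$, and put
$$\Pi(X,W)=X+\sum_\alpha\iota_\alpha(W_\alpha).$$
By Taylor's theorem, (iv) applies to each unit vector of $E_\alpha$.

Fix $x_0\in\Sigma$. Only the indices with $x_0\in B_\alpha$ contribute to $\Psi$ near $x_0$, and their planes $E_\alpha$ are mutually orthogonal. Consider the subspace of $\R^N\times\C^{\mathcal A}$ on which $X$ is orthogonal to these planes and the remaining $W_\alpha$ vanish. The map $\Pi$ is an isometry on this subspace. By (iv), $\Psi$ differs from its projection to the subspace by $O_*(\e^{L+1})$ near $x_0$. The length scale of $\Psi$ in the coordinates $(\psi,\zeta)$ is $\e f\geq\e$. It follows that $\Pi\Psi$ still satisfies (ii).

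Use a cutoff function of $s/\ell$ to pass from $\Phi$ to $\Pi\Psi$ as $s$ goes from $-2\ell$ to $-\ell$. By (iii), this preserves (ii). Extend by $\Phi$ over the rest of $K'$, and multiply by $\e^{-1}$. We get an immersion
$$G_\e:K'\cup\big(\Sigma\times\{0\leq s\leq\e^{-3}\}\big)\to\R^N$$
which equals $\e^{-2}F$ outside $\{s\geq-2\ell\}$.

This family is close to the model. To see this at $(x_0,s_0)$, take the element of $\mathcal P$ formed by the pairs $(\chi_\alpha(x_0),d\phi_\alpha(x_0))$ with $x_0\in B_\alpha$, adding pairs with $\chi_j=0$ if necessary. For $|\psi|\leq1$ we have
$$\phi_\alpha(\e\psi)/\e=\text{const}+d\phi_\alpha(x_0)\cdot\psi+O_*(\e),$$
and likewise for $\Phi(\e\psi,0)/\e$. The planes $E_\alpha$ are orthogonal to the tangent space of $\Phi$ at $x_0$ up to $O(\e^{L+1})$. So (i) gives the claim for $s\geq-\ell$. For $-3\e^{-1/20}\leq s\leq-\ell$, both $G_\e$ and $Y$ are locally within $O_*(\e^{3/4})$ of affine isometric maps in $(\psi,s)$.

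Fix $r\in(r_2,r_3)$, and let $K_\e=K'\cup\{\e^2\rho\leq r\}$. On the part of its $4$-neighborhood $\Omega_\e$ where $s\geq0$, we have $f\leq C\e^{-2}$ and $\zeta\leq2\log(1/\e)+C$. The volume of $\Omega_\e$ is at most $C\e^{-2m-2n}\leq\e^{-b}$. Since $f\geq1$, closeness to the model bounds all $\nabla^iA$, and (ii) gives $|\nabla^iH|\leq C_i\e^L$. Thus hypotheses (a) and (c) of Lemma \ref{correct} hold.

\medskip

\noindent{\bf Step 3:} {\em Hypothesis (b) of Lemma \ref{correct} holds.}

\smallskip

Let $u$ have compact support in $\Omega_\e$. Put $z_1=\e^{-1/40}$ and $z_2=\e^{-1/20}$. Note that $\zeta=s+O(1)$ for $s\leq0$, and that $\ell\ll z_1\ll z_2$. Let $\|u\|_{\rm out}$ be the $L^2$ norm of $u$ over $\{\zeta\geq-3z_1\}$.

Let $\theta_1$ be a cutoff which equals $1$ outside $\{\zeta\geq-2z_1\}$ and vanishes for $\zeta\geq-z_1$. On its support, $G_\e=\e^{-2}F$. Lemma \ref{linear}(1), applied to the fixed immersion $F$ of $K'$, gives $\|\theta_1u\|\leq C\e^{-4}\|J(\theta_1u)\|$. We bound $[J,\theta_1]u$ by interior elliptic estimates, and obtain
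\begin{equation}\label{inner}
\|u\|\leq C\e^{-4}\big(\|Ju\|+\|u\|_{\rm out}\big).
\end{equation}

Let $\theta_2$ be a cutoff which equals $1$ for $\zeta\geq-z_2$ and is supported in $\{\zeta\geq-2z_2\}$. Apply Lemma \ref{carleman} to $\theta_2u$. The weight $e^\lambda$ in that lemma satisfies $e^\lambda\asymp(1+|\zeta|)^{-\Lambda}$ for $\zeta\leq0$. For $\zeta\geq0$ we have $\partial_\zeta\log f\leq1\leq\partial_\zeta\lambda\leq\pi\Lambda$. Hence $e^\lambda/f\geq C^{-1}z_1^{-\Lambda}$ on $\{\zeta\geq-3z_1\}$, and $e^\lambda f\leq C\e^{-7\Lambda-2}$ on the support of $\theta_2u$. On the support of $d\theta_2$ we have $e^\lambda f\leq Cz_2^{-\Lambda}$. Using interior estimates for the commutator again, we get
$$z_1^{-\Lambda}\|u\|_{\rm out}\leq C\e^{-1/10}\big(\e^{-7\Lambda-2}\|Ju\|+z_2^{-\Lambda}\|u\|\big).$$
Since $\Lambda\geq200$, we have $(z_1/z_2)^\Lambda\leq\e^5$, and so
$$\|u\|_{\rm out}\leq C\e^{-8\Lambda}\|Ju\|+C\e^{49/10}\|u\| .$$
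Insert this in \eqref{inner} and absorb the last term. For small $\e$,
$$\|u\|\leq C\e^{-8\Lambda-4}\|Ju\|\leq\e^{-b}\|Ju\| .$$

\medskip

\noindent{\bf Step 4:} {\em The exact solution.}

\smallskip

Lemma \ref{correct} gives minimal immersions $F^+=\e^2(G_\e+u_\e)$ of $K_\e$. They converge to $F$ in $C^3$ near $K$, and hence smoothly on $K$. Outside $\{s\geq-2\ell\}$ they are uniformly close to $F$. On $K_\e\cap\{s\geq-2\ell\}$, property (i) gives
$$F^+(x,s)=F(x)+\e^2\rho(s)\sum_\alpha\chi_\alpha(x)\,\iota_\alpha(e^{i\phi_\alpha/\e})+o(1)$$
uniformly, where $F(x)$ is the value of $F$ at $x\in\Sigma$. The sum is a unit vector. Its inner product with $F(x)$ is $O(\e)$, because $E_\alpha\perp F(x_\alpha)$. Therefore
\begin{equation}\label{pyth}
|F^+(x,s)|^2=|F(x)|^2+(\e^2\rho(s))^2+o(1).
\end{equation}

Restrict $F^+$ to the subdomain of $K_\e$ bounded by the graph
$$\e^2\rho(s)=\sqrt{r^2-|F(x)|^2}.$$
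This subdomain is $K$ with a collar added. Identify it with $K^+$ by a diffeomorphism which is the identity on $K$. For small $\e$, \eqref{pyth} gives (1) and (2).

The metric of $F^+$ is at least $(1-o(1))\e^4ds^2$, and $\rho(s)\leq1+s$ for $s\geq0$. So every path from $K$ to $\partial K^+$ has length at least $(1-o(1))\sqrt{r^2-r_1^2}$. Since $r>r_2$, this gives (3).
\end{proof}

\section{Minimal Submanifolds of Arbitrary Topology in $\R^N$}\label{secmain}

We now alternate the two operations along an exhaustion. Because $N(n)$ depends neither on the domain nor on the immersion, infinitely many steps can be carried out in the same $\R^N$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $F_0$ be the given immersion, and let $K=K_0\subset K_1\subset\cdots$ be as in Lemma \ref{exhaust}. We may assume that $\mathbb B=\{|y|<R\}$ with $0<R\leq\infty$. Choose $-1=r_0<r_1<r_2<\cdots$ tending to $R$, such that $|F_0|<r_1$ on $K$ and
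$$\sum_i d_i=\infty,\qquad\text{where } d_i=\sqrt{r_{2i+2}^2-r_{2i+1}^2}.$$
For example, for $j\geq1$ take $r_j=jr_1$ if $R=\infty$, and $r_j=R-c/j$ with $c$ small if $R<\infty$.

For $i\geq0$ we construct a minimal embedding $F_{i+1}$ of $K_{i+1}$, as close to $F_i$ on $K_i$ as we like, such that
\begin{enumerate}
\item[(A)] $|F_{i+1}|<r_{2i+3}$ on $K_{i+1}$, and $|F_{i+1}|>r_{2i+2}$ on $\partial K_{i+1}$;
\item[(B)] $|F_{i+1}|>r_{2i}$ on $K_{i+1}-\Int K_i$;
\item[(C)] the induced distance from $K_i$ to $\partial K_{i+1}$ is greater than $d_i$.
\end{enumerate}

\medskip

\noindent{\em The inductive step.} We know that $F_i(\partial K_i)\subset\Sh(r_{2i},r_{2i+1})$. Apply Theorem \ref{push} with the radii $r_{2i},\dots,r_{2i+3}$. This adds a collar and moves the boundary into $\Sh(r_{2i+2},r_{2i+3})$. If $K_{i+1}$ has a new handle, attach it inside this shell by Theorem \ref{bridge}. The resulting immersion of $K_{i+1}$ satisfies (A), (B) and (C). These conditions are open in $C^1(K_{i+1})$, so by Lemma \ref{generic} we can also make it an embedding.

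\medskip

\noindent{\em The limit.} Being an embedding of $K_{i+1}$ is an open condition in $C^1(K_{i+1})$ as well. Choose the successive approximations so close that the $F_i$ converge smoothly on compact sets to a map $F$ which retains all these conditions on every $K_{i+1}$. We can keep $F$ as close to $F_0$ on $K$ as required.

Then $F$ is an injective minimal immersion of $M$. It takes values in $\mathbb B$ by (A). By (B), $|F|>r_{2i}$ outside $K_i$, so $F:M\to\mathbb B$ is proper, and hence an embedding. By (C), every divergent path has infinite length, so $F$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $K$ be a closed coordinate ball in $M$, mapped by its chart into $\R^n\subset\R^{N(n)}$. Apply Theorem \ref{main2} with $\mathbb B=\R^{N(n)}$.
\end{proof}

\section{Final Remarks}\label{secremarks}

\subsection{The codimension}
Our $N(n)$ is very large, and we have not estimated it. Theorem \ref{bridge} and Lemma \ref{generic} need only $N\geq2n+1$. The remaining dimensions are used in Step 2 of Theorem \ref{push}. For orientable surfaces, $N=5$ suffices \cite{AFL}.

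\medskip
\noindent{\bf Question:} {\em Does every open $n$-manifold admit a proper minimal embedding in $\R^{2n+1}$?}

\subsection{Area minimizing examples}
The surfaces of \cite{Co,MW} minimize area, and so do complex submanifolds. Our argument says nothing about stability. The Carleman estimate is used precisely so that the stability of $Y$ need not be decided.

\medskip
\noindent{\bf Question:} {\em Does every orientable open manifold admit a proper area minimizing embedding in some Euclidean space?}

\section{Appendix}

We keep the notation of Section \ref{secbridge}.

\subsection{The expansion along the boundary}

\begin{lem}\label{expansion}
For every $L\geq1$ and all small $\e$, there is an immersion $\Psi$ of the form given in Step 1 of Theorem \ref{push}, with properties (i)--(iv).
\end{lem}

\begin{proof}
{\em The equations.} For a map $\Psi(x,t)$ whose $t$-slices are immersed, let $h$ be the metric induced on the slices. Put
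$$\mathcal M\Psi=\Psi_{tt}+(\partial_t\log\sqrt{\det h})\Psi_t+\Delta_h\Psi,$$
$$Z_0=|\Psi_t|^2-1,\qquad Z=\la\Psi_t,d_x\Psi\ra .$$
Thus $\mathcal M\Psi$ is the Laplacian of $\Psi$ for the metric $dt^2+h$, and this is the induced metric when $Z_0$ and $Z$ vanish. Direct differentiation gives
\begin{equation}\label{constraints}
\begin{aligned}
\la\mathcal M\Psi,\Psi_t\ra&=\tfrac12\partial_tZ_0+(\partial_t\log\sqrt{\det h})Z_0+\operatorname{div}_hZ,\\
\la\mathcal M\Psi,d_x\Psi\ra&=\partial_tZ+(\partial_t\log\sqrt{\det h})Z-\tfrac12d_xZ_0 .
\end{aligned}
\end{equation}

The data $\Phi,\chi_\alpha,\phi_\alpha$ depend on $\e$, but they obey uniform bounds. We hold them fixed, expand in a separate parameter $\delta$, and set $\delta=\e$ at the end. Let
$$t=\delta s,\qquad X=\Phi(x,0)+\delta U,\qquad W_\alpha=\delta a_\alpha e^{i\phi_\alpha/\delta}.$$
The oscillating factors cancel in $Z_0$, in $Z$, and in
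$$h=|d_x\Phi(x,0)+\delta\, d_xU|^2+\sum_\alpha|ia_\alpha\, d\phi_\alpha+\delta\, d_xa_\alpha|^2 .$$
Write $'=\partial_s$ and $\kappa=(\log\sqrt{\det h})'$. The equation $\delta\mathcal M\Psi=0$ becomes
\begin{gather}
U''+\kappa U'+\delta\Delta_h\big(\Phi(\cdot,0)+\delta U\big)=0,\label{eqU}\\
\begin{split}
a_\alpha''+\kappa a_\alpha'&-|d\phi_\alpha|_h^2\,a_\alpha\\
&+i\delta\big(2\la d\phi_\alpha,d_xa_\alpha\ra_h+a_\alpha\Delta_h\phi_\alpha\big)+\delta^2\Delta_ha_\alpha=0 .
\end{split}\label{eqa}
\end{gather}
We solve these by formal series $U=\sum\delta^jU^j$ and $a=\sum\delta^ja^j$.

Since $\Phi$ is minimal and $(x,t)$ are Fermi coordinates, one formal solution is the Taylor series of $\Phi$. It has $a=0$ and
$$U^j_\Phi=\partial_t^{j+1}\Phi(x,0)\,\frac{s^{j+1}}{(j+1)!}.$$
We want a different solution, which starts with
$$U^0=T\,\partial_t\Phi(x,0),\qquad a_\alpha^0=\rho\chi_\alpha .$$
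Then $h^0=f^2\gamma$ by Lemma \ref{nash}, and the equations of order zero are those of the model.

For a function $y$ on $\{s\geq0\}$, write $y\in S^\mu$ if $|\partial_x^\beta\partial_s^iy|\leq C(1+s)^{\mu-i+\eta}$ for all $\beta$, $i$ and $\eta>0$, with $C$ independent of $\e$ and $x$.

\medskip

\noindent{\bf Claim:} {\em The coefficients can be chosen so that $a^j\in S^1$ and $U^j\in S^0$; so that $a^j$ and $U^j-U^j_\Phi$ decay exponentially as $s\to-\infty$, uniformly and with all derivatives; and so that $a^j_\alpha=0$ for $x\notin\supp\chi_\alpha$.}

\medskip

This holds for $j=0$. Suppose that it holds below order $j$. The known terms contribute coefficients in $S^2$ to $h$, in $S^{-2}$ to $h^{-1}$, and in $S^{-1}$ to $\kappa$. Note that $U^j$ enters $h$ only at order $j+1$. So the part of \eqref{eqa} of order $j$ is an equation $\mathcal La^j=w$ with a known source $w\in S^{-1}$. Each term of $w_\alpha$ contains some $a_\alpha^i$ with $i<j$, or a derivative of it. Hence $w_\alpha$ decays exponentially at $-\infty$ and vanishes for $x\notin\supp\chi_\alpha$.

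The operator $\mathcal L$ is an ordinary differential operator at each $x$, acting on the at most $q$ components with $x\in B_\alpha$. Linearizing \eqref{eqa} at $\delta=0$ gives
$$\mathcal Ly=y''+\frac{mf'}fy'-\frac m{f^2}y+m\rho'\Big(\frac{\rho}{f^2}\la\chi,\operatorname{Re}y\ra\Big)'\chi+\frac{2\rho^2}{f^4}\,\Gamma\operatorname{Re}y,$$
where $\chi=(\chi_\alpha)$ and $\Gamma_{\alpha\beta}=\chi_\alpha\chi_\beta\la d\phi_\alpha,d\phi_\beta\ra_\gamma^2$. The matrix $\Gamma$ is the Gram matrix of the tensors $\chi_\alpha\, d\phi_\alpha^2$, so it is positive semidefinite. By Lemma \ref{nash}, $|\chi|=1$ and $\Gamma\chi=m\chi$.

As $s\to-\infty$, the coefficients of $\mathcal L$ differ from those of $y''-my$ by $O(\rho^2)$. Fix $s_*$ sufficiently negative, depending only on $n$. By a contraction argument, $\mathcal Ly=w$ has a unique solution which is bounded in $C^1$ on $(-\infty,s_*]$ and has $y(s_*)=0$. It decays exponentially, because it is bounded and $y''-my$ does. Continue it to all $s$, and call it $a^j$. For $x\notin\supp\chi_\alpha$, the equation for the component $\alpha$ is decoupled and homogeneous, so that component is zero.

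As $s\to+\infty$, regard $\mathcal Ly=w$ as a first order system for $(y,sy')$ in the variable $\log s$. Its coefficients converge, uniformly on $\mathcal P$, to constants. The exponents $\nu$ of the solutions $s^\nu y_0$ of the limit system are as follows.
\begin{itemize}
\item For imaginary $y_0$, we get $\nu^2+(m-1)\nu-m=0$.
\item For a real eigenvector $y_0\perp\chi$ of $\Gamma$, with eigenvalue $\mu\geq0$, we get $\nu^2+(m-1)\nu-m+2\mu=0$.
\item For $y_0=\chi$, we get $\nu^2+(2m-1)\nu=0$.
\end{itemize}
In every case $\operatorname{Re}\nu\leq1$. Since $s^2w\in S^1$, variation of constants and Gronwall's inequality give $|y|+s|y'|=O(s^{1+\eta})$ for every $\eta>0$. The constants are uniform because $\mathcal P$ is compact. The $x$-derivatives of $y$ solve the same problem with sources of the same kind, and the higher $s$-derivatives are estimated from the equation. This proves the claim for $a^j$.

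The part of \eqref{eqU} of order $j$ now reads $f^{-m}(f^m(U^j)')'=w$, with a known source $w\in S^{-2}$. As $s\to-\infty$, the coefficients of $h$ up to order $j$ are exponentially close to those belonging to $\Phi$. So $y=U^j-U^j_\Phi$ must satisfy an equation $(f^my')'=\tilde w$, where $\tilde w$ decays exponentially. We define $y$ by integrating twice from $-\infty$. For $s\geq0$, integration gives $(U^j)'\in S^{-1}$ and $U^j\in S^0$. The claim is proved.

Once $h$ is known, the recursion for $U$ acts linearly on each component of $\Phi$ separately. Hence the bounds for $\la U^j,v\ra$ at $x$ hold with an extra factor, namely the size of finitely many derivatives of $\la\Phi,v\ra$ at $(x,0)$. This will give (iv).

\medskip

{\em The constraints.} The coefficients of the series $Z_0$ and $Z$ tend to $0$ as $s\to-\infty$, because both vanish for $\Phi$. By \eqref{constraints},
$$\tfrac12Z_0'+\kappa Z_0+\delta\operatorname{div}_hZ=0,\qquad Z'+\kappa Z-\tfrac12\delta\, d_xZ_0=0 .$$
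If all coefficients of order less than $j$ vanish, then $f^{2m}Z_0^j$ and $f^mZ^j$ are independent of $s$, and so they vanish too. Thus $Z_0=0$ and $Z=0$ as formal series.

\medskip

{\em Truncation.} Keep the terms with $j\leq L$, and restrict to $-2\ell\leq s\leq\e^{-3}$. In this range, $U^j$ and $a^j/f$ are $O(\e^{-\eta})$ for every $\eta>0$, together with all their derivatives by $\partial_x$ and $\partial_\zeta$. In particular, $f^{-2}h$ is uniformly close to $\gamma$ for $0\leq\delta\leq\e$.

Consider $Z_0$, $Z/f$, and $f$ times the left sides of \eqref{eqU} and \eqref{eqa}, as functions of $\delta\in[0,\e]$. Their $\delta$-derivatives of order at most $L$ vanish at $\delta=0$. Those of order $L+1$ are $O_*(\e^{-\eta})$ for every $\eta>0$. By Taylor's theorem, all these quantities are $O_*(\e^L)$ at $\delta=\e$.

Now set $\delta=\e$. The induced metric equals $dt^2+h$ up to a relative error $O_*(\e^L)$, and $\mathcal M\Psi=O_*(\e^{L-1}/f)$. This proves (ii). Properties (i) and (iv) follow from the bounds on the coefficients. Finally, for $-2\ell\leq s\leq-\ell$, the exponentially decaying terms are smaller than any power of $\e$, and the Taylor remainder of $\Phi$ is $O_*((\e\ell)^{L+2})$. This proves (iii).
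\end{proof}

\subsection{A Carleman estimate}

Put
$$p(\zeta)=\frac\pi2+\arctan\zeta,\qquad\omega=\partial_\zeta p=\frac1{1+\zeta^2},\qquad\lambda(\zeta)=\Lambda\int_0^\zeta p .$$
Since $p=|\zeta|^{-1}+O(|\zeta|^{-3})$ as $\zeta\to-\infty$, we have $e^\lambda\asymp(1+|\zeta|)^{-\Lambda}$ for $\zeta\leq0$.

\begin{lem}\label{carleman}
There is a constant $\Lambda\geq200$, depending only on $n$, with the following property. Let $G_\e$ be close to the model, in any $\R^N$. Then there is a constant $C$ such that, for small $\e$,
$$\|e^\lambda f^{-1}u\|\leq C\e^{-1/10}\,\|e^\lambda f\,Ju\|$$
for all normal fields $u$ supported in $\{\zeta\geq-2\e^{-1/20},\ s\leq\e^{-5/2}\}$.
\end{lem}

\begin{proof}
In this proof, $c$ denotes constants depending only on $n$. Norms and integrals refer to the product metric $\bar g=d\zeta^2+\e^{-2}\gamma$, and $\nabla$ is the normal connection of $G_\e$.

The metric of $G_\e$ is $f^2(\bar g+O_*(\e^{3/4}))$. Therefore
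$$f^{\frac{n+2}2}J\,f^{-\frac{n-2}2}=P+\mathcal E,\qquad P=\Delta^\perp_{\bar g}+V,$$
where
$$V=f^2\mathcal B-f^{-\frac{n-2}2}\,\partial_\zeta^2f^{\frac{n-2}2}$$
is symmetric, and $\mathcal E$ is a second order operator with coefficients $O(\e^{3/4})$. Let $R^\perp$ be the normal curvature. We claim that for small $\e$,
\begin{equation}\label{decay}
\begin{gathered}
|\nabla_\zeta V|+|R^\perp(\partial_\zeta,\cdot)|\leq ce^{-|\zeta|}+\e^{1/2},\\
|V|\leq c\min(1,e^\zeta)+\e^{1/2}.
\end{gathered}
\end{equation}
By Definition \ref{close}, it is enough to check this for $Y$, without the terms $\e^{1/2}$.

As $\zeta\to-\infty$, the second fundamental form of $Y$ and the function $f-1$ are $O(e^\zeta)$, with all derivatives. As $\zeta\to+\infty$, dilate $Y$ by $1/f(\zeta_0)$ on a unit ball centered at height $\zeta_0$. Up to a translation, the result is within $O(e^{-\zeta_0})$ of the cone $e^{\zeta-\zeta_0}\mathbf e(\psi)$, with all derivatives. The same is true of $f/f(\zeta_0)$ and $e^{\zeta-\zeta_0}$. The cone is dilation invariant, and its normal spaces are constant along rays. So $\nabla_\zeta V$ and $R^\perp(\partial_\zeta,\cdot)$ vanish on it. These bounds are uniform on $\mathcal P$, and extra flat normal directions do not affect them. This proves \eqref{decay}.

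On the region considered, $|\zeta|\leq2\e^{-1/20}$. Also $c^{-1}(1+|\zeta|)^{-1}\leq p\leq\pi$. Hence
\begin{equation}\label{weights}
\begin{gathered}
|\nabla_\zeta V|+|R^\perp(\partial_\zeta,\cdot)|\leq cp\omega,\qquad |V|+\omega\leq cp^2,\\
|\partial_\zeta^2\omega|\leq cp^2\omega,\qquad p^2\omega\geq c^{-1}\e^{1/5}.
\end{gathered}
\end{equation}

Write $P_\lambda=e^\lambda Pe^{-\lambda}=P_++P_-$, with
$$P_+=\Delta_{\bar g}^\perp+V+\Lambda^2p^2,\qquad P_-=-2\Lambda p\nabla_\zeta-\Lambda\omega .$$
Let $v$ be supported in the region, and let $e_1,\dots,e_m$ be an orthonormal frame tangent to $\Sigma$. Integration by parts gives
\begin{align*}
2\int\la P_+v,P_-v\ra=\int\Big[&4\Lambda\omega|\nabla_\zeta v|^2+\big(4\Lambda^3p^2\omega-\Lambda\partial_\zeta^2\omega\big)|v|^2\\
&+2\Lambda p\la(\nabla_\zeta V)v,v\ra\\
&+4\Lambda p\sum_i\la\nabla_{e_i}v,R^\perp(e_i,\partial_\zeta)v\ra\Big].
\end{align*}
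Put $I_0=\int p^2\omega|v|^2$ and $I_1=\int\omega|\nabla v|^2$. For $\Lambda\geq1$, \eqref{weights} and Young's inequality yield
$$\|P_\lambda v\|^2\geq\|P_+v\|^2+(4\Lambda^3-c\Lambda^2)I_0-I_1 .$$
Pairing $P_+v$ with $\omega v$, and using \eqref{weights} again, we find
\begin{align*}
I_1&=\int\Big[-\omega\la P_+v,v\ra+\omega\la Vv,v\ra+\big(\Lambda^2p^2\omega+\tfrac12\partial_\zeta^2\omega\big)|v|^2\Big]\\
&\leq\|P_+v\|^2+c\Lambda^2I_0 .
\end{align*}
Thus $\|P_\lambda v\|^2\geq(4\Lambda^3-c\Lambda^2)I_0$. Fix $\Lambda\geq200$ so large that this factor is at least $1$. The choice depends only on $n$.

The last inequality of \eqref{weights} now gives $\|v\|\leq c\e^{-1/10}\|P_\lambda v\|$. On unit balls, $P_\lambda$ is uniformly elliptic with uniformly smooth coefficients. Summing the local elliptic estimates, we get
$$\|v\|_{H^2}\leq C\big(\|P_\lambda v\|+\|v\|\big)\leq C\e^{-1/10}\|P_\lambda v\| .$$
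The derivatives of $\lambda$ are bounded, so $\|e^\lambda\mathcal Ee^{-\lambda}v\|\leq C\e^{3/4}\|v\|_{H^2}$. For small $\e$ this term can be absorbed, which leaves
$$\|v\|\leq C\e^{-1/10}\|e^\lambda(P+\mathcal E)e^{-\lambda}v\| .$$
Take $v=e^\lambda f^{(n-2)/2}u$. The volume element of $G_\e$ is comparable to $f^n$ times that of $\bar g$, so this is the stated inequality.
\end{proof}

\end{document}
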